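\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\cc}{{\mathbb{C}}}
\newcommand{\zz}{{\mathbb{Z}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ta}{{\tilde a}}
\newcommand{\tX}{{\tilde X}}
\newcommand{\tz}{{\tilde z}}
\newcommand{\ts}{{\tilde s}}
\newcommand{\tze}{{\tilde \zeta}}
\newcommand{\txi}{{\tilde \xi}}
\newcommand{\hm}{{\hat m}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}

\begin{document}

\title[Uniqueness for the vortex-wave system]
{Uniqueness for the vortex-wave system with a non-constant vorticity
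near the point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the planar vortex-wave system has at most one solution when
the initial vorticity is integrable, bounded, and has a logarithmic modulus
of continuity at the initial position of each point vortex. This includes
H\"older continuous vorticities; earlier results required a constant
vorticity near the vortices. Continuous dependence on the data follows.
For a vorticity that is only bounded we do not obtain uniqueness, but we
show that two solutions differ by at most $Ce^{-1/(Ct)}$ at time $t$.
\end{abstract}

\maketitle

\section{Introduction}

The vortex-wave system describes a planar ideal fluid whose vorticity is the
sum of a bounded function $\omega_t$ and of point vortices
$z_1(t),\dots,z_J(t)$ with strengths $\gamma_1,\dots,\gamma_J\neq0$.
Identifying $\rr^2$ with $\cc$ and setting $K(x)=i/(2\pi\bar x)$, it reads
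\begin{equation}\label{vw}
\begin{cases}
\partial_t\omega_t+\big(u_t+\sum_k\gamma_kK(\cdot-z_k)\big)\cdot\nabla\omega_t=0,
\qquad u_t=K*\omega_t,\\[3pt]
\dot z_j=u_t(z_j)+\sum_{k\neq j}\gamma_kK(z_j-z_k).
\end{cases}
\end{equation}
It was introduced by Marchioro-Pulvirenti \cite{mp}, see also Starovoitov
\cite{s}. It arises as the limit of a small rigid body immersed in a fluid
\cite{gls} and as an inviscid limit of the Navier-Stokes equations \cite{nn}.

Existence is well understood. Marchioro-Pulvirenti \cite{mp} constructed a
global solution for $\omega_0\in L^1\cap L^\infty$ when the $\gamma_j$ have
the same sign, in particular when $J=1$. Unbounded vorticities are treated in
\cite{lmn,clmn}.

Uniqueness has been an open question since \cite{mp}. Without point vortices
it is Yudovich's theorem \cite{y}. With a vortex, it was suggested in
\cite{mp} that uniqueness holds if $\omega_0$ is {\it constant} near the
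vortex. This was proved by Starovoitov \cite{s} under an additional
regularity assumption, and by Lacave-Miot \cite{lm} for bounded vorticities.
To our knowledge, this is still the best available result, and the question
has remained open even for $\omega_0\in C^\infty_c$ with
$\nabla\omega_0(z_1(0))\neq0$.

We prove here that uniqueness holds as soon as, for some constants $c_j$,
\begin{equation}\label{logmod}
|\omega_0(x)-c_j|\leq \frac{C}{\log(1/|x-z_j(0)|)}
\qquad\hbox{for $x$ near $z_j(0)$.}
\end{equation}
No regularity is required elsewhere. This settles the question for smooth and
for H\"older continuous data. It does not settle it for all bounded data: if,
for instance, a vortex starts on the boundary of a patch, we only show that
two solutions agree to infinite order at $t=0$.

The difficulty comes from the shear. At distance $r$ from a vortex, the fluid
turns with an angular speed of order $r^{-2}$. A radial error $\epsilon$ thus
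becomes an angular error $t\epsilon/r^3$, and a direct Gronwall argument has a
rate that blows up like a negative power of $r$. When $\omega_0$ is constant
near the vortex, errors made in this region do not affect the vorticity.
In general they do.

Our starting point is the method by which Fournier \cite{f} proved uniqueness
for the Landau equation with a Coulomb potential. One couples the trajectories
of two solutions, and one cuts the kernel at a scale tied to the distance
between them. Below this scale, the two solutions are estimated separately,
using that their densities are bounded. Above it, one uses the derivative of
the kernel, which only just fails to be integrable. A logarithm is lost, and
an Osgood argument concludes. For the Euler equation, this scheme goes back to
\cite{y}, see also \cite{mpb}.

Near a vortex, this computation is not sufficient at a fixed time. We carry it
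out on the {\it time integral} of the radial velocity. Two particles at
angular distance $\delta$, whose radii have ratio $e^\sigma$, pass each other
in a time of order $\delta r^2/\sigma$, and their radial interaction almost
cancels during this passage. This gains exactly the factor $r^2$ lost through
the shear. All the dyadic pairs $(\delta,\sigma)$ then contribute equally.
The sum over $\delta$ produces the same logarithm as in \cite{f}. The sum over
$\sigma$ has about $\log(1/r)$ terms, which is what \eqref{logmod} compensates.
To know that the particles do pass each other regularly, we need the estimate
itself on shorter time intervals, so that the proof is an induction on time
scales.

Several ingredients have antecedents. The cancellation is a Lagrangian form of
the Orr mechanism behind inviscid damping, see Bedrossian-Masmoudi \cite{bm}
and, near a point vortex, Ionescu-Jia \cite{ij}. Integrating a singular force
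along trajectories is classical for the Vlasov-Poisson equation, see
Pfaffelmoser \cite{pf} and Feistl-Held and Pickl \cite{fp}. Distances whose
anisotropy depends on a logarithm of the error were used by Lazarovici-Pickl
\cite{lp} and Iacobelli \cite{i}.

\section{Main result}

The initial data are $\omega_0\in L^1\cap L^\infty(\cc)$ and distinct points
$z_1^0,\dots,z_J^0$. We set $\cO=\cc\setminus\{z_1^0,\dots,z_J^0\}$. A map
$\cO\to\cc$ is called measure preserving if it pushes the Lebesgue measure
forward to itself.

\begin{defi}\label{dfs}
A solution to \eqref{vw} on $[0,T]$ consists of absolutely continuous paths
$z_j$ and $X(\cdot,a)$, $a\in\cO$, starting from $z_j^0$ and $a$, with the
following properties. For each $t\in[0,T]$, the $z_j(t)$ are distinct, and
$X(t,\cdot)$ is measure preserving and avoids them. Moreover, with
$u_t(x)=\int K(x-X(t,b))\omega_0(b)db$,
$$
\dot z_j=u_t(z_j)+\sum_{k\neq j}\gamma_kK(z_j-z_k),\qquad
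\partial_tX=u_t(X)+\sum_k\gamma_kK(X-z_k).
$$
\end{defi}

The vorticity $\omega_t$ is the image of $\omega_0$ by $X(t,\cdot)$. This is
the Lagrangian formulation of \cite{mp}. For its equivalence with the
formulation in the sense of distributions when $J=1$, see \cite{lm}.

For $x>0$, let
$$\lambda(x)=\log(e+1/x).$$
This function is decreasing and larger than $1$, $x\lambda(x)$ is increasing,
and $\lambda(xy)\leq\lambda(x)+\lambda(y)$. Let $A:[1,\infty)\to[1,\infty)$ be
non-decreasing, with $A(x)/x$ non-increasing, and put $\alpha=A\circ\lambda$.
We consider the condition that, for some constants $c_1,\dots,c_J$ and $C$,
\begin{equation}\label{hyp}
|\omega_0(x)-c_j|\leq C\,\frac{\alpha(|x-z_j^0|)}{\lambda(|x-z_j^0|)}
\qquad\hbox{for all $j$ and a.e. $x$.}
\end{equation}
Since $\omega_0$ is bounded, this is a restriction only near $z_j^0$. For
$A\equiv1$ it is \eqref{logmod}, and for $A(x)=x$ it always holds.

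\begin{thm}\label{mr}
Let $T>0$ and $\omega_0\in L^1\cap L^\infty$.

\noindent (i) Assume \eqref{hyp} with $\int_1^\infty \frac{dx}{xA(x)}=\infty$.
Then there is at most one solution on $[0,T]$.

\noindent (ii) Under the same assumption, let $(X^n,z^n)$ be solutions on
$[0,T]$ whose initial vorticities are bounded in $L^\infty$ and tend to
$\omega_0$ in $L^1$. Assume that $z^n_j(0)\to z_j^0$ and that
$\inf_{n,t,j\neq k}|z_j^n(t)-z_k^n(t)|>0$. Then $(X^n,z^n)$ converges, locally
uniformly on $[0,T]\times\cO$, to the solution with data $(\omega_0,z^0)$.

\noindent (iii) Without assuming \eqref{hyp}, for any two solutions with the
same data, there is $C$ such that for all $t\in(0,T]$,
$$\sup_a|X(t,a)-\tX(t,a)|+\max_j|z_j(t)-\tz_j(t)|\leq Ce^{-1/(Ct)}.$$
\end{thm}

Points (i) and (ii) apply with $A\equiv1$, and also with $A(x)=1+\log x$.
Combined with the existence result of \cite{mp}, they show that the system
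with one vortex is globally well-posed for such data. We do not claim that
the condition on $A$ is sharp.

Section \ref{prel} gathers estimates on the velocity field and a decomposition
of the radial velocity. Section \ref{one} contains the main inequality, from
which Theorem \ref{mr} is deduced in Section \ref{concl}. Until then, we
assume \eqref{hyp} for some $A$, and we fix two solutions with the same data.
We choose $r_0\in(0,1]$ such that, in both solutions, the vortices remain at
mutual distance at least $4r_0$, and we put $r_1=10^{-4}r_0$. Constants $C$
may depend on $T$, $r_0$, the data and the constants in \eqref{hyp}.

\section{Preliminaries}\label{prel}

We begin with the usual estimate at a fixed time.

\begin{lem}\label{loglip}
Let $Y,\tilde Y$ be measure preserving, with $\sup|Y-\tilde Y|\leq d$, and let
$|x-\tilde x|\leq d$. Then $\int|K(x-Y(b))||\omega_0(b)|db\leq C$ and
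$$\int|K(x-Y(b))-K(\tilde x-\tilde Y(b))|\,|\omega_0(b)|db\leq Cd\lambda(d).$$
\end{lem}

\begin{proof}
The first bound is obtained by splitting at $|x-Y(b)|=1$. For the second one,
put $p=x-Y(b)$ and $\tilde p=\tilde x-\tilde Y(b)$. Where $|p|\leq4d$, we have
$|\tilde p|\leq6d$, and each of the two kernels contributes at most $Cd$.
Elsewhere, $|K(p)-K(\tilde p)|=|p-\tilde p|/(2\pi|p||\tilde p|)\leq Cd|p|^{-2}$,
which contributes at most $Cd\lambda(d)$.
\end{proof}

Thus the vortices, and the particles at distance at least $r_0$ from them,
have bounded speeds. In particular $|X(t,a)-a|\leq C$.

We now fix $j$, which we omit from the notation, and we move with $z_j$. We
set $\zeta_b=X(t,b)-z_j(t)$ for $b\in\cO$, and $\zeta_b=z_k(t)-z_j(t)$ for
$b=z_k^0$, $k\neq j$. With
$$m(db)=\frac1{2\pi}\Big(\omega_0(b)db+\sum_{k\neq j}\gamma_k\delta_{z_k^0}(db)\Big),
\qquad g=\frac{\gamma_j}{2\pi},\qquad\Omega_b=\frac g{|\zeta_b|^2},$$
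the equations give
\begin{equation}\label{eqz}
\dot\zeta_b=i\Omega_b\zeta_b+w_b,\qquad w_b=v_t(\zeta_b),\qquad
v_t(y)=i\int\Big(\frac1{\bar y-\bar\zeta_{b'}}+\frac1{\bar\zeta_{b'}}\Big)m(db'),
\end{equation}
where the self-interaction is omitted from $w_b$ if $b$ is an atom of $m$.
In this section and in Proposition \ref{key}, the objects without and with a
tilde each come from one of our two solutions, {\it possibly the same one}.
We write $d_t=\sup_b|\zeta_b(t)-\tze_b(t)|$, the atoms being included.

\begin{lem}\label{vel}
If $d\geq d_t$, $|y|,|\tilde y|\leq2r_0$ and $|y-\tilde y|\leq d$, then
\begin{gather}
|v_t(y)|\leq C|y|\lambda(|y|),\qquad
|v_t(y)-\tilde v_t(\tilde y)|\leq Cd\lambda(d),\label{v1}\\
\int|w_b|\,|m|(db)\leq C,\qquad
\int|w_b-\tilde w_b|\,|m|(db)\leq Cd\lambda(d).\label{v2}
\end{gather}
\end{lem}

\begin{proof}
Lemma \ref{loglip} handles the part of $v_t$ due to $\omega_0$, at any point.
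The other vortices are at distance at least $2r_0$ from $y$, from $\tilde y$
and from each other, so that they contribute $Cd$ to the differences. This
gives the second bound in \eqref{v1}, and the first one follows since
$v_t(0)=0$. In \eqref{v2}, there only remain the terms $K(\zeta_b-\zeta_{b'})$
with $b\in\cO$ and $b'$ an atom, and we integrate them in $b$ using Lemma
\ref{loglip}.
\end{proof}

We use logarithmic coordinates $\xi_a=\log\zeta_a=s_a+i\theta_a$, in the
cylinder $\rr+i(\rr/2\pi\zz)$, and we write
$\xi_{ab}=\xi_a-\xi_b=s_{ab}+i\theta_{ab}$. For $a\in\cO$, \eqref{eqz} becomes
\begin{equation}\label{eqxi}
\dot s_a=\Re E_a,\qquad\dot\theta_a=\Omega_a+\Im E_a,\qquad
\hbox{where }E_a=v_t(\zeta_a)/\zeta_a.
\end{equation}

\begin{lem}\label{rad}
(i) For $b\in\cO$ and $t\in[0,T]$,
$C^{-1}\leq\lambda(|\zeta_b(t)|)/\lambda(|b-z_j^0|)\leq C$.

\noindent (ii) There is $\kappa_0\in(0,1]$ such that, if
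$h\lambda(r)\leq\kappa_0$ and $10^{-4}r\leq\rho\leq r_0$, no particle crosses
the annulus $\{\rho\leq|y|\leq2\rho\}$ in a time at most $h$.
\end{lem}

\begin{proof}
By \eqref{v1}, $|\dot s_b|\leq C\lambda(|\zeta_b|)$ when $|\zeta_b|\leq2r_0$.
This gives (ii). It also shows that the logarithm of
$\lambda(|\zeta_b|\land r_0)$ has a bounded derivative, whence (i).
\end{proof}

Put $\hm(b)=(\omega_0(b)-c_j)/2\pi$. By \eqref{hyp}, Lemma \ref{rad}-(i) and
the monotonicity properties of $A$, for a.e. $b$,
\begin{equation}\label{amp}
|\hm(b)|\leq C\alpha(r)/\lambda(r)\qquad\hbox{if }
r/1000\leq|\zeta_b(t)|\leq1000r\hbox{ for some $t$.}
\end{equation}

Distances will be measured with a weight on the radial direction. For
$\xi=s+i\theta$ and $N\geq1$, we set $|\xi|_N=|\theta|+N|s|$, where $|\theta|$
is the distance from $\theta$ to $2\pi\zz$. For $r,h,\ell>0$, let
$$N(r,h)=\max(1,h/r^2),\qquad\Lambda(r,\ell)=\alpha(r)\lambda(r\land r\ell).$$

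\begin{defi}\label{close}
Let $r\in(0,r_1]$, $\ell,h>0$, $N=N(r,h)$, and let $I\subset[0,T]$ be a compact
interval of length at most $h$. For $a,\ta\in\cO$, we say that $(\zeta,a)$ and
$(\tze,\ta)$ are $(r,\ell,h)$-close on $I$ if, at all times of $I$,

\noindent (a) $|\zeta_a|,|\tze_\ta|\in[r/20,20r]$ and
$1\land|\xi_a-\txi_\ta|_N\leq\ell$;

\noindent (b) $d_t\leq r\ell$, and $1\land|\xi_b-\txi_b|_N\leq\ell$ for all
$b\in\cO$ with $|\zeta_b|\in[r/1000,1000r]$.
\end{defi}

Point (b) is automatic if the two solutions are the same. The next lemma
reduces everything to the radial variable.

\begin{lem}\label{ang}
(i) If $r\leq r_1$, $d_t\leq r\ell$, $|\zeta_a|,|\tze_\ta|\in[r/1000,1000r]$ and
$1\land|\xi_a-\txi_\ta|_1\leq\ell$, then
$|E_a-\tilde E_\ta|\leq C\ell\lambda(r\land r\ell)$.

\noindent (ii) If $(\zeta,a)$ and $(\tze,\ta)$ are $(r,\ell,h)$-close on $I$,
then $\xi=s+i\theta=\xi_a-\txi_\ta$ satisfies, for $N=N(r,h)$ and any $t_0\in I$,
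$$\sup_I|\xi|_N\leq C\big(|\xi(t_0)|_N+N\osc_Is+h\ell\Lambda(r,\ell)\big).$$
\end{lem}

\begin{proof}
If $\ell\geq1$, (i) follows from $|E_a|+|\tilde E_\ta|\leq C\lambda(r)$.
Otherwise $|\zeta_a-\tze_\ta|\leq Cr\ell$, and we use \eqref{v1}. For (ii),
\eqref{eqxi} and (i) give
$|\dot\theta|\leq Cr^{-2}|s|+C\ell\Lambda(r,\ell)$, and $hr^{-2}\leq N$.
\end{proof}

Finally, we write the radial velocity as a sum of angular derivatives. We fix
a smooth even function $\chi$, equal to $1$ on $[-1/2,1/2]$ and supported in
$[-1,1]$. The letter $\delta$ will range over $\{1,1/2,1/4,\dots\}$. For a
function $H(y,y')$, we denote by $\partial_\theta H$ the derivative of
$H(e^{i\varphi}y,y')$ at $\varphi=0$.

\begin{lem}\label{dec}
There are smooth functions $p_\delta$ on the cylinder, supported in
$\{|s|\leq1\land2\delta,\ |\theta|\leq4\delta\}$, and a smooth function $H$ on
$(\cc\setminus\{0\})\times\cc$, depending only on $y'/y$, with
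\begin{equation}\label{symb}
|\nabla^kp_\delta|\leq C_k\delta^{-k},\qquad
|\nabla_y^k\nabla_{y'}^lH|\leq C_{k,l}|y|^{2-k}(|y|+|y'|)^{-2-l},
\end{equation}
such that, whenever $|\zeta_a|\leq20r_1$,
\begin{equation}\label{split}
\dot s_a=\sum_\delta e^{-2s_a}\int_\cO\partial_\theta p_\delta(\xi_{ab})\hm(b)db
+\int(\Omega_a-\Omega_b)\partial_\theta H(\zeta_a,\zeta_b)m(db).
\end{equation}
\end{lem}

\begin{proof}
Write $q=e^\xi$ and $p(\xi)=-\log|1-q|-\Re q$, so that
$\partial_\theta p=\Im(\frac q{q-1}+q)$. By \eqref{eqz},
$$\dot s_a=e^{-2s_a}\Re(\bar\zeta_av_t(\zeta_a))
=e^{-2s_a}\int\partial_\theta p(\xi_{ab})m(db).$$
We split $p=\chi(s)p+(1-\chi(s))p$.

Let $L$ be smooth, constant on $[0,1/2]$ and equal to $\log$ on $[1,\infty)$.
The function $f(x)=L(2x)-L(x)-\log2$ is constant near $0$ and vanishes for
$x\geq1$, and $\log x=L(x)+\sum_\delta f(x/\delta)$. Thus
$\chi p=\sum_\delta p_\delta$, with
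$$p_1=-\chi(s)\big[L(|1-q|)+f(|1-q|)+\Re q\big],\qquad
p_\delta=-\chi(s)f(|1-q|/\delta)\quad(\delta\leq1/2).$$
These functions have the stated supports and bounds. No atom of $m$ satisfies
$|s_{ab}|\leq1$. Moreover $\int\partial_\theta p_\delta(\xi_{ab})db=0$, because
$b\mapsto\zeta_b$ is measure preserving and the Lebesgue measure is
$e^{2s}dsd\theta$. We may therefore replace $m(db)$ by $\hm(b)db$.

Next, $\Omega_a-\Omega_b=ge^{-2s_a}(1-e^{2s_{ab}})$. With $q=y/y'$, we define
$$H=\frac{1-\chi(s)}{g(1-|q|^2)}\times
\begin{cases}-\log|1-q|-\Re q&\hbox{if }|q|<1,\\
-\log|1-1/q|-\Re q&\hbox{if }|q|>1,\end{cases}$$
and $H=0$ if $|q|=1$. The two expressions on the right have the same
$\theta$-derivative as $p$, which gives \eqref{split}. For $|q|\leq1$, $H$ is
a smooth function of $q$ vanishing to second order at $0$. For $|q|\geq1$, it
is a smooth function of $q'=1/q$, namely
$(1-\chi)(|q'|^2\log|1-q'|+\Re q')/(g(1-|q'|^2))$. The bounds on $H$ follow.
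\end{proof}

\section{A one-step inequality}\label{one}

We now define the distance between our two solutions. Given $h>0$, a vortex
$j$ and $a\in\cO$, we put, in the frame of this vortex,
$$r_{j,a}=\max(|\zeta_a|,|\tze_a|),\qquad
\Delta_{j,a}=r_{j,a}\big(1\land|\xi_a-\txi_a|_{N(r_{j,a},h)}\big).$$
Since $|1-e^\xi|$ is comparable to $1\land|\xi|_1$ for $\Re\xi\leq0$,
\begin{equation}\label{comp}
|\zeta_a-\tze_a|\leq C\Delta_{j,a},\qquad\hbox{and}\qquad
\Delta_{j,a}\leq C|\zeta_a-\tze_a|\quad\hbox{if }r_{j,a}\geq\sqrt h.
\end{equation}
Hence the following function is bounded on $[0,T]$:
$$D_h(t)=\sup_a|X(t,a)-\tX(t,a)|+\max_j|z_j(t)-\tz_j(t)|
+\max_j\sup_a\Delta_{j,a}(t).$$

\begin{thm}\label{fonda}
There are $\kappa',d_0>0$ and $B\geq1$ with the following property. Let
$d\in(0,d_0]$ and $h=h(d):=\kappa'/(\alpha(d)\lambda(d))$. If $D_h(t_0)\leq d$,
then $D_h\leq Bd$ on $[t_0,t_0+h]\cap[0,T]$.
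\end{thm}

It rests on the following estimate, whose proof is postponed to the end of the
section. For $N>1$, it improves on the bound given by Lemma \ref{ang}-(i) by
the factor $N=h/r^2$.

\begin{prop}\label{key}
There are $\kappa\in(0,\kappa_0]$ and $C_0\geq1$ such that, if $(\zeta,a)$ and
$(\tze,\ta)$ are $(r,\ell,h)$-close on $I$ and $h\Lambda(r,\ell)\leq\kappa$, then
$$N(r,h)\osc_I(s_a-\ts_\ta)\leq C_0h\ell\Lambda(r,\ell).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{fonda}]
We take $\kappa'\leq\kappa$, and $d_0\leq r_1/2$ so small that
$\sqrt h\leq r_1/4$. Let $I=[t_0,t_0+h]\cap[0,T]$ and
$d_*=\max(d,\sup_ID_h)$. We will check that
\begin{equation}\label{goal}
d_*\leq C(d+\kappa'd_*),
\end{equation}
with $C$ independent of $\kappa'$ and $d$. The result follows by choosing
$\kappa'\leq1/(2C)$ and $B=2C$.

By Lemma \ref{loglip}, $|\dot z_j-\dot\tz_j|\leq Cd_*\lambda(d)$, whence
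$|z_j-\tz_j|\leq d+C\kappa'd_*$ on $I$. We now fix $a\in\cO$ and distinguish
three cases.

\smallskip
{\it Case 1: $r_{j,a}(t_0)\leq d$ for some $j$.} By Lemma \ref{rad}-(ii),
$\Delta_{j,a}\leq r_{j,a}\leq2d$ on $I$.

\smallskip
{\it Case 2: $r:=r_{j,a}(t_0)\in(d,r_1]$ for some $j$.} Let $N=N(r,h)$. At time
$t_0$, we have $\Delta_{j,a}\leq d<r$, so that $|\xi_a-\txi_a|_N\leq d/r<1$.
By Lemma \ref{rad}-(ii), $|\zeta_a|$ and $|\tze_a|$ remain in $[r/20,20r]$.

We claim that $(\zeta,a)$ and $(\tze,a)$ are $(r,\ell,h)$-close on $I$, with
$\ell=10^{10}d_*/r$. Indeed $d_t\leq2d_*\leq r\ell$, and nothing more is needed
if $\ell\geq1$. If $\ell<1$ and $|\zeta_b|\in[r/1000,1000r]$, then
$r_{j,b}\in[r/1000,1001r]$, so that
$$1\land|\xi_b-\txi_b|_N\leq1001^2\Delta_{j,b}/r_{j,b}\leq\ell.$$
This applies in particular to $b=a$.

Since $r\land r\ell\geq d$, we have $h\Lambda(r,\ell)\leq\kappa'$. Proposition
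\ref{key} and Lemma \ref{ang}-(ii) give
$\sup_I|\xi_a-\txi_a|_N\leq C(d/r+\kappa'\ell)$. Hence
$\Delta_{j,a}\leq C(d+\kappa'd_*)$ on $I$.

In Cases 1 and 2, \eqref{comp} and the bound on the vortices imply that
$|X(t,a)-\tX(t,a)|\leq C(d+\kappa'd_*)$. As $r_{k,a}\geq r_0$ for $k\neq j$,
\eqref{comp} then gives the same bound for $\Delta_{k,a}$.

\smallskip
{\it Case 3: $r_{j,a}(t_0)>r_1$ for all $j$.} In both solutions, the particle
is at distance at least $r_1/2$ from the vortices at time $t_0$, and thus at
least $r_1/4$ on $I$. By Lemma \ref{loglip},
$|\partial_tX-\partial_t\tX|\leq Cd_*\lambda(d)$. Therefore
$|X(t,a)-\tX(t,a)|\leq d+C\kappa'd_*$, and \eqref{comp} bounds all the
$\Delta_{j,a}$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\cP_n$ be the statement of the proposition, restricted to
$N(r,h)\leq2^n$. We prove $\cP_n$ by induction. In this proof, the constants
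$C$ {\it do not depend on $n$, $C_0$ or $\kappa$}. We will choose first $C_0$
and then $\kappa$. We write $N=N(r,h)$ and $\Lambda=\Lambda(r,\ell)$.

\step1 If $N=1$, then $|\dot s_a-\dot\ts_\ta|\leq C\ell\Lambda$ by
\eqref{eqxi} and Lemma \ref{ang}-(i). Hence $\cP_0$ holds if $C_0$ is large
enough. From now on, we assume $\cP_n$.

\step2 We first deduce from $\cP_n$ an estimate on two particles of the same
solution. Let $I$ have length at most $h$, let $t_*\in I$, and assume that
\begin{equation}\label{Gh}
r=|\zeta_a(t_*)|\leq r_1,\quad|s_{ab}(t_*)|\leq1,\quad
|\xi_{ab}(t_*)|_N\leq\ell,\quad N\leq2^n,\quad h\Lambda\leq\kappa.
\end{equation}
We claim that, for a constant $C_1\geq1$ independent of $n$, $C_0$ and
$\kappa$, and with $M=C_0C_1$,
\begin{equation}\label{G}
\sup_I|\xi_{ab}|_N\leq C_1\ell,\qquad N\osc_Is_{ab}\leq Mh\ell\Lambda.
\end{equation}
Let $\ell_*=\max(\ell,\sup_I|\xi_{ab}|_N)$. By Lemma \ref{rad}-(ii),
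$(\zeta,a)$ and $(\zeta,b)$ are $(r,\ell_*,h)$-close on $I$. As
$\Lambda(r,\ell_*)\leq\Lambda$, $\cP_n$ gives
$N\osc_Is_{ab}\leq C_0h\ell_*\Lambda$. Lemma \ref{ang}-(ii) then yields
$\ell_*\leq C\ell+C(C_0+1)\kappa\ell_*$. If $\kappa$ is small enough in terms
of $C_0$, we obtain $\ell_*\leq C_1\ell$ with $C_1=2C$, and \eqref{G} follows.
We also require that
\begin{equation}\label{small}
M\kappa\leq1,\qquad\kappa\leq(r_1/20)^2.
\end{equation}

\step3 We turn to $\cP_{n+1}$. Consider two close particles as in the
statement, with $1<N\leq2^{n+1}$. Then $h=Nr^2$, and $r\leq r_1/20$ because
$h\leq\kappa$. Denote by $[\,\cdot\,]_I$ the increment between the endpoints
of $I$. The assumptions are inherited by subintervals, so that it suffices to
prove that
\begin{equation}\label{aim}
\big|[s_a-\ts_\ta]_I\big|\leq Cr^2\ell\Lambda.
\end{equation}
If $\ell>10^{-3}$, we will bound $|[s_a]_I|$ and $|[\ts_\ta]_I|$ separately by
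$Cr^2\Lambda(r,1)$, and in that case we replace $\ell$ by $1$. This is
legitimate, because our estimates on a single particle only use that its
radius lies in $[r/20,20r]$ and that $h\Lambda\leq\kappa$. Thus either
$\ell=1$ or $\ell\leq10^{-3}$ below, and differences are only estimated when
$\ell\leq10^{-3}$.

In this step, we treat the last term of \eqref{split}. By \eqref{eqz}, its
integral over $I$ equals $[\Gamma]_I-\int_I\cR\,dt$, where
$$\Gamma=\int H(\zeta_a,\zeta_b)m(db),\qquad
\cR=\int\big(\nabla_yH\cdot w_a+\nabla_{y'}H\cdot w_b\big)m(db).$$
Put $\varpi_b=r^2(r+|\zeta_b|)^{-2}$. Then
$\int\varpi_b|m|(db)\leq Cr^2\lambda(r)$ and, by \eqref{symb},
\begin{equation}\label{Hb}
|H|+r|\nabla_yH|+(r+|\zeta_b|)|\nabla_{y'}H|\leq C\varpi_b.
\end{equation}
By \eqref{v1}, $|w_b|\leq C(r+|\zeta_b|)\lambda(r)$ when $|\zeta_b|\leq r_0$,
in particular for $b=a$. When $|\zeta_b|>r_0$, we have
$|\nabla_{y'}H|\leq Cr^2$ and we use \eqref{v2}. This gives
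$|\Gamma|\leq Cr^2\lambda(r)$ and $|\cR|\leq Cr^2\lambda(r)^2$.

If $\ell\leq10^{-3}$, then $|\zeta_a-\tze_\ta|\leq2\ell|\zeta_a|$ and
$|\zeta_b-\tze_b|\leq r\ell$. By \eqref{symb}, the differences between the
values of $H$, $\nabla_yH$, $\nabla_{y'}H$ at $(\zeta_a,\zeta_b)$ and at
$(\tze_\ta,\tze_b)$ satisfy \eqref{Hb} with an additional factor $C\ell$.
Moreover, \eqref{v1} bounds $|w_a-\tilde w_\ta|$, and $|w_b-\tilde w_b|$ when
$|\zeta_b|\leq r_0$, by $Cr\ell\Lambda$. Using \eqref{v2} for the other $b$,
we get
$$|\Gamma-\tilde\Gamma|\leq Cr^2\ell\lambda(r),\qquad
|\cR-\tilde\cR|\leq Cr^2\ell\lambda(r)\Lambda.$$
Since $h\Lambda\leq1$, the contribution to \eqref{aim} is at most
$Cr^2\ell\lambda(r)$ in both cases.

\step4 We now cut each $p_\delta$ according to the time that two particles
need to pass each other. Let
$$h_\delta=\frac h{800}\min\big(1,\sqrt{\delta/\ell}\big),\qquad
\sigma_\delta=\frac{\delta r^2}{h_\delta}.$$
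Since $\lambda(r\delta)\leq\lambda(r\ell)+\lambda(\delta/\ell)$ and
$1+\lambda(x)\leq3x^{-1/2}$ for $x\leq1$, we have
\begin{equation}\label{logs}
\alpha(r)\lambda(r\delta)\leq3\Lambda\max\big(1,\sqrt{\ell/\delta}\big),
\qquad\hbox{whence}\qquad
h_\delta\,\alpha(r)\lambda(r\delta)\leq3\kappa/800.
\end{equation}
We write, with $\sigma$ ranging over $\{2^k\sigma_\delta,\ k\geq1\}$,
$$p_\delta=p_\delta\chi(s/\sigma_\delta)+\sum_\sigma p_{\delta,\sigma},\qquad
p_{\delta,\sigma}=p_\delta\big(\chi(s/\sigma)-\chi(2s/\sigma)\big).$$
The function $p_{\delta,\sigma}$ vanishes unless $\sigma\leq8\delta$. As
$8\delta/\sigma_\delta\leq r^{-2}$, {\it at most $C\lambda(r)$ values of
$\sigma$ occur}. We denote by $S_\delta$ and $F_{\delta,\sigma}$ the
contributions of $p_\delta\chi(s/\sigma_\delta)$ and $p_{\delta,\sigma}$ to the
integral of \eqref{split} over $I$.

Let $\psi=\chi(s/\sigma_\delta)\partial_\theta p_\delta$. We have
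$|\psi|\leq C/\delta$, and the set of the $b$ with $\psi(\xi_{ab})\neq0$ has
measure at most $Cr^2\delta\sigma_\delta$ at each time. Hence
\begin{equation}\label{S1}
|S_\delta|\leq Ch\sigma_\delta\leq Cr^2\sqrt{\delta\ell}\qquad
\hbox{if }\delta\leq\ell.
\end{equation}
Let now $\delta>\ell$, so that $\ell\leq10^{-3}$. Suppose that $|s_{ab}|\leq1$
or $|\ts_{\ta b}|\leq1$ at some time of $I$. By Lemma \ref{rad}-(ii) and since
$d_t\leq r/1000$, both $|\zeta_b|$ and $|\tze_b|$ stay in $[r/1000,1000r]$ on
$I$. By closeness and Lemma \ref{ang}-(i), we thus have on $I$
\begin{equation}\label{dif}
|\xi_a-\txi_\ta|_N+|\xi_b-\txi_b|_N\leq2\ell,\qquad
|E_a-\tilde E_\ta|+|E_b-\tilde E_b|\leq C\ell\Lambda.
\end{equation}
As $N\sigma_\delta\geq\delta$, we have
$|\partial_\theta\psi|+N^{-1}|\partial_s\psi|\leq C\delta^{-2}$. Therefore
$$|e^{-2s_a}\psi(\xi_{ab})-e^{-2\ts_\ta}\psi(\txi_{\ta b})|
\leq Cr^{-2}\ell\delta^{-2},$$
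and the left-hand side vanishes outside a set of measure
$Cr^2\delta\sigma_\delta$. This gives
\begin{equation}\label{S2}
|S_\delta-\tilde S_\delta|\leq Ch\sigma_\delta\ell/\delta\leq Cr^2\ell\qquad
\hbox{if }\delta>\ell.
\end{equation}

\step5 We fix $\delta$ and $\sigma\leq8\delta$, and we set
$$h'=\frac{\delta r^2}\sigma\leq h_\delta,\qquad
G=\frac{p_{\delta,\sigma}}{g(1-e^{2s})},\qquad
\mu=Mh'\alpha(r)\lambda(r\delta).$$
By \eqref{small} and \eqref{logs}, $\mu\leq1$. The function $G=G(s,\theta)$ is
supported in $\{\sigma/4\leq|s|\leq1\land\sigma,\ |\theta|\leq4\delta\}$, and
\begin{equation}\label{Gb}
|\partial_\theta^k\partial_s^lG|\leq C\delta^{-k}\sigma^{-1-l}
\qquad(k+l\leq3).
\end{equation}
We cut $I$ into at most $2h/h'$ intervals $I'$ of length at most $h'$. Since
$e^{-2s_a}\partial_\theta p_{\delta,\sigma}(\xi_{ab})
=(\Omega_a-\Omega_b)\partial_\theta G(\xi_{ab})$, we have
\begin{equation}\label{F}
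F_{\delta,\sigma}=\int\Big([G(\xi_{ab})]_I+\sum_{I'}R_{I'}(b)\Big)\hm(b)db,
\end{equation}
where
$$R_{I'}(b)=\int_{I'}(\Omega_a-\Omega_b)\partial_\theta G(\xi_{ab})dt
-[G(\xi_{ab})]_{I'}.$$

Fix $I'=[t_0,t_1]$. Write $\xi_{ab}=s+i\theta$, $s^0=s(t_0)$, $\eta=s-s^0$, and
$$\Phi(s^0,\eta,\theta)=G(s^0+\eta,\theta)-G(s^0,\theta).$$
We have $\Omega_a-\Omega_b=\dot\theta-\Im(E_a-E_b)$, and
$\dot\theta\,\partial_\theta G(s^0,\theta)$ is the time derivative of
$G(s^0,\theta)$. Consequently,
\begin{equation}\label{R}
\begin{split}
R_{I'}(b)=&-\Phi(s^0,\eta(t_1),\theta(t_1))
+\int_{I'}\partial_\theta\Phi(s^0,\eta,\theta)\dot\theta\,dt\\
&-\int_{I'}\partial_\theta G(s,\theta)\Im(E_a-E_b)dt.
\end{split}
\end{equation}

We call $b$ {\it active} if $\xi_{ab}(t_*)$ lies in the support of $G$ for some
$t_*\in I'$. By its definition, $R_{I'}(b)$ vanishes if $b$ is not active. For
an active $b$, we apply Step 2 on $I'$ with the parameters $h'$,
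$r'=|\zeta_a(t_*)|\in[r/20,20r]$ and $\ell'=404\delta$. Let us check
\eqref{Gh}. First, $r'\leq r_1$ and $|s_{ab}(t_*)|\leq1$. Next,
$N'=N(r',h')$ satisfies
$$\frac\delta{400\sigma}\leq N'\leq\frac{400\delta}\sigma,\qquad
N'\leq\max\Big(1,\frac{400h}{800r^2}\Big)\leq2^n,$$
so that $|\xi_{ab}(t_*)|_{N'}\leq\ell'$. Finally, $\lambda(x/20)\leq5\lambda(x)$
and $\alpha(x/20)\leq5\alpha(x)$. Hence
$\Lambda(r',\ell')\leq25\alpha(r)\lambda(r\delta)$, and
$h'\Lambda(r',\ell')\leq\kappa$ by \eqref{logs}.

We deduce from \eqref{G} that, on $I'$,
\begin{equation}\label{geo1}
|\theta|\leq C\delta,\qquad|s|\leq C\sigma,\qquad|\eta|\leq C\mu\sigma.
\end{equation}
Also $|\zeta_b|\in[r/1000,1000r]$ by Lemma \ref{rad}-(ii). Lemma \ref{ang}-(i)
and the identity $r^{-2}\sigma=\delta/h'$ then give
\begin{equation}\label{geo2}
|E_a-E_b|\leq C\delta\lambda(r\delta)\leq C\mu\delta/h',\qquad
|\dot\theta|\leq C\delta/h'.
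\end{equation}
By \eqref{geo1} at time $t_0$, the active labels lie in a set of measure at
most $Cr^2\delta\sigma$. They satisfy \eqref{amp}.

By \eqref{Gb} and \eqref{geo1},
$|\partial^k_\theta\Phi|\leq C\mu\delta^{-k}\sigma^{-1}$ for $k=0,1$. With
\eqref{geo2}, each of the three terms in \eqref{R} is thus bounded by
$C\mu/\sigma$. In \eqref{F}, the boundary term is at most $C/\sigma$, and it
is also supported in a set of measure $Cr^2\delta\sigma$. Hence
$$|F_{\delta,\sigma}|\leq C\frac{\alpha(r)}{\lambda(r)}r^2\delta
\Big(1+\frac{h\mu}{h'}\Big).$$
For $\delta\leq\ell$, we have $h\mu/h'\leq3M\kappa\sqrt{\ell/\delta}$ by
\eqref{logs}. Summing over $\sigma$ and using \eqref{small}, we find
\begin{equation}\label{F1}
\sum_\sigma|F_{\delta,\sigma}|\leq C\alpha(r)r^2\sqrt{\delta\ell}\qquad
\hbox{if }\delta\leq\ell.
\end{equation}

\step6 We now estimate $F_{\delta,\sigma}-\tilde F_{\delta,\sigma}$ when
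$\delta>\ell$. Put $\epsilon=\ell/\delta$ and $\beta=h'/h$, both at most $1$.
Here $\alpha(r)\lambda(r\delta)\leq\Lambda$, so that
$\mu\leq Mh\Lambda\beta\leq\beta$. Let $b$ be active on $I'$ for $(\zeta,a)$.
The case where it is active for $(\tze,\ta)$ is identical, since \eqref{dif}
is symmetric and \eqref{geo1}-\eqref{geo2} then hold with tildes.

We have $1/N=\beta\sigma/\delta$ and
$|\Omega_a-\tilde\Omega_\ta|+|\Omega_b-\tilde\Omega_b|\leq Cr^{-2}\ell/N=C\ell/h$.
Recalling that $h\Lambda\leq1$, we obtain from \eqref{dif}, on $I'$,
\begin{gather*}
|\theta-\tilde\theta|\leq2\epsilon\delta,\qquad
|s-\ts|+|\eta-\tilde\eta|\leq6\epsilon\beta\sigma,\\
|\dot\theta-\dot{\tilde\theta}|+|(E_a-E_b)-(\tilde E_\ta-\tilde E_b)|
\leq C\ell/h=C\epsilon\beta\delta/h'.
\end{gather*}
To compare the two values of $\Phi$, we first change $(s^0,\theta)$ with
$\eta$ fixed, and then we change $\eta$. By \eqref{Gb} and \eqref{geo1}, for
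$k=0,1$,
\begin{align*}
|\partial_\theta^k\Phi(s^0,\eta,\theta)
-\partial_\theta^k\Phi(\ts^0,\tilde\eta,\tilde\theta)|
&\leq\frac C{\delta^k\sigma}\Big[\frac{|\eta|}\sigma
\Big(\frac{|s^0-\ts^0|}\sigma+\frac{|\theta-\tilde\theta|}\delta\Big)
+\frac{|\eta-\tilde\eta|}\sigma\Big]\\
&\leq\frac{C\epsilon\beta}{\delta^k\sigma}.
\end{align*}
Similarly,
$|\partial_\theta^kG(s,\theta)-\partial_\theta^kG(\ts,\tilde\theta)|
\leq C\epsilon\delta^{-k}\sigma^{-1}$. We insert these bounds and \eqref{geo2}
in the three terms of \eqref{R}, noting that
$|\dot{\tilde\theta}|\leq C\delta/h'$. This gives
\begin{align*}
|R_{I'}(b)-\tilde R_{I'}(b)|
&\leq C\frac{\epsilon\beta}\sigma
+Ch'\Big(\frac{\epsilon\beta}{\delta\sigma}\cdot\frac\delta{h'}
+\frac\mu{\delta\sigma}\cdot\frac{\epsilon\beta\delta}{h'}\Big)
+Ch'\Big(\frac\epsilon{\delta\sigma}\cdot\frac{\mu\delta}{h'}
+\frac1{\delta\sigma}\cdot\frac{\epsilon\beta\delta}{h'}\Big)\\
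&\leq C\epsilon\beta/\sigma.
\end{align*}
There are at most $2/\beta$ intervals $I'$, and the boundary terms in
\eqref{F} differ by at most $C\epsilon/\sigma$. Each of these differences is
supported in a set of measure $Cr^2\delta\sigma$ on which \eqref{amp} holds.
Thus
$|F_{\delta,\sigma}-\tilde F_{\delta,\sigma}|\leq Cr^2\ell\alpha(r)/\lambda(r)$,
and
\begin{equation}\label{F2}
\sum_\sigma|F_{\delta,\sigma}-\tilde F_{\delta,\sigma}|\leq C\alpha(r)r^2\ell
\qquad\hbox{if }\delta>\ell.
\end{equation}

\step7 We sum \eqref{S1} and \eqref{F1} over $\delta\leq\ell$, for each of the
two particles, and we find $C\alpha(r)r^2\ell$. We sum \eqref{S2} and
\eqref{F2} over the at most $C\lambda(\ell)$ values $\delta\in(\ell,1]$, and we
find $C\alpha(r)\lambda(\ell)r^2\ell$. Since $r\leq1$,
$\alpha(r)\lambda(\ell)\leq\Lambda$. Together with Step 3, this proves
\eqref{aim}, with a constant independent of $n$, $C_0$ and $\kappa$.

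We choose $C_0$ larger than this constant and than the one of Step 1, and then
$\kappa\leq\kappa_0$ as required in Step 2. As $Nr^2=h$, $\cP_{n+1}$ holds.
\end{proof}

\section{Conclusion}\label{concl}

It remains to iterate Theorem \ref{fonda}. This is a discrete form of Osgood's
argument.

\begin{proof}[Proof of Theorem \ref{mr}]
Consider two solutions with the same data, satisfying \eqref{hyp} for some
$A$. Let $B_1=2B$. The ratio $\lambda(d)/\lambda(B_1d)$ tends to $1$ as
$d\to0$, and $A(x)/x$ is non-increasing. Decreasing $d_0$ if necessary, we
thus have $h(B_1d)\leq2h(d)$, and so $D_{h(B_1d)}\leq2D_{h(d)}$, for all
$d\leq d_0$.

Fix $d\leq d_0$ and $n\geq1$. Since $D_h(0)=0$ for every $h$, we can apply
Theorem \ref{fonda} successively with $B_1^{-n}d,\dots,B_1^{-1}d$, on
consecutive time intervals. Letting $n\to\infty$, we obtain
\begin{equation}\label{fin}
\sup_a|X(t,a)-\tX(t,a)|+\max_j|z_j(t)-\tz_j(t)|\leq d
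\end{equation}
for all $t\in[0,T]$ with $t<\tau(d):=\sum_{k\geq1}h(B_1^{-k}d)$. With
$\lambda_1=\lambda(1/B_1)$, we have
$\lambda(B_1^{-k}d)\leq\lambda(d)+k\lambda_1$, and therefore
$$\tau(d)\geq\frac{\kappa'}{\lambda_1}
\int_{\lambda(d)+\lambda_1}^\infty\frac{dx}{xA(x)}.$$

\smallskip
{\it Point (i).} Here $\tau(d)=\infty$ for all $d\leq d_0$. Letting $d\to0$ in
\eqref{fin}, we see that the two solutions coincide on $[0,T]$.

\smallskip
{\it Point (ii).} The constants of Lemmas \ref{loglip} and \ref{rad} are
uniform in $n$. Hence the $z^n_j$ are uniformly Lipschitz continuous, and
$|X^n(t,a)-a|\leq C$. By Lemma \ref{rad}-(i), for $n$ large, the trajectories
issued from a compact subset of $\cO$ stay at a uniformly positive distance
from the vortices. There, the velocity fields are uniformly bounded and
log-Lipschitz. The $X^n$ are thus equicontinuous on compact subsets of
$[0,T]\times\cO$, and every subsequence has a further subsequence converging
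locally uniformly to some $(X,z)$.

By dominated convergence, $X(t,\cdot)$ is measure preserving. Writing $K$ as
the sum of a bounded continuous function and of a function with a small $L^1$
norm, we see that $u^n_t(x)\to u_t(x)$ for all $(t,x)$. The $u^n_t$ being
uniformly bounded and equicontinuous, we can pass to the limit in the
integrated form of the equations. Thus $(X,z)$ is a solution with data
$(\omega_0,z^0)$. It is unique by (i), so that the whole sequence converges.

\smallskip
{\it Point (iii).} We take $A(x)=x$, for which \eqref{hyp} always holds. Then
$\tau(d)\geq c/\lambda(d)$ for some $c>0$. For $t$ small, we apply \eqref{fin}
with $d$ defined by $\lambda(d)=c/(2t)$, and this $d$ is at most
$2e^{-c/(2t)}$. For the other values of $t$, it suffices to recall that the
left-hand side of \eqref{fin} is bounded.
\end{proof}

\begin{thebibliography}{99}
\bibitem{lm} C. Lacave, E. Miot, {\it Uniqueness for the vortex-wave system
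when the vorticity is constant near the point vortex}, SIAM J. Math. Anal. 41
(2009), 1138--1163.
\end{thebibliography}

\end{document}
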